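\documentclass[11pt,a4paper]{article}
\usepackage[american]{babel}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{example}{Example}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\gen}{\mathfrak{g}}

\begin{document}

\title{There are only finitely many polyhedra without diagonals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In the tetrahedron and in Cs\'asz\'ar's torus, any two vertices are joined by an edge. Abstract triangulated surfaces with this property exist for infinitely many genera, and it has been open whether infinitely many of them can be realized as polyhedra in three-space. We prove that only finitely many can. More strongly, there is a constant $c>0$ such that every embedded closed polyhedral surface with a sufficiently large number $n$ of vertices has at least $cn^2$ diagonals. Thus Heawood's bound on the genus is not even asymptotically attained by polyhedra, and no vertex-minimal triangulation of a surface of large genus is realizable. The obstruction lies in the vertex stars: a surface with few diagonals has stars that wind in a spiral, and these cannot close up without creating many diagonals.

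\medskip\noindent
\textbf{2020 Mathematics Subject Classification:} 52B70, 52C10, 05C10.

\medskip\noindent
\textbf{Keywords:} Polyhedral surface, vertex star, Cs\'asz\'ar's torus, neighborly triangulation, Heawood's bound.
\end{abstract}

\setlength{\parindent}{0pt}
\setlength{\parskip}{1ex}

\section{Introduction}\label{sec:intro}

A single vertex of an embedded polyhedral surface can carry an arbitrary amount of negative curvature. Banchoff and G\"unther \cite{BG19} studied such vertices by treating a vertex star as a simple spherical polygon, and they showed that embeddedness restricts its Gauss image. One of their central examples is the torus found by Cs\'asz\'ar in 1949 \cite{C49}. Like the tetrahedron, it has no diagonals, and no third polyhedron of this kind is known. Behind this example lies a basic question: does embeddedness limit the topology that a given number of vertices can carry?

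Euler's formula gives Heawood's bound $\gen\leq (n-3)(n-4)/12$ for the genus of a surface with $n$ vertices, with equality exactly if there are no diagonals. Abstract triangulations attain it for all $n\geq4$ congruent to $0,3,4$ or $7$ modulo $12$ \cite{R74}. For $n=12$, Bokowski and Guedes de Oliveira \cite{BO00} showed by computer that one of the $59$ orientable triangulations is not realizable in $\R^3$, and Schewe \cite{S10} excluded all of them. Obstruction theories were developed by Novik \cite{N00} and Timmreck \cite{T08}. In the other direction, McMullen, Schulz, and Wills \cite{MSW83} built polyhedra whose genus has order $n\log n$. Ziegler \cite{Z08} expected that large triangulations without diagonals are never realizable, and noted that no general method for proving this was available. Schewe suggested that in every genus above four, a polyhedron needs more vertices than an abstract triangulation. To our knowledge, no improvement of Heawood's bound for all large polyhedra was known. We improve it by a constant factor. This confirms Ziegler's expectation, and Schewe's for all large genera. The proof is by compactness and gives no explicit constants, so it does not decide whether Cs\'asz\'ar's torus is the last example.

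In Section~\ref{sec:main}, we state the main theorem and pass to a limit of hypothetical counterexamples. In Section~\ref{sec:stack}, we find a positive proportion of faces that lie on top of each other like a stack of paper. This step uses the isotropic position of Barthe and Forster \cite{B98,F02}, and it is modeled on the proof of Kelly's theorem by Dvir, Saraf, and Wigderson \cite{DSW14}. An ordered version of the argument of Ruzsa and Szemer\'edi \cite{RS78} then shows that the level of a face in the stack is determined by one of its vertices. In Section~\ref{sec:normal}, we deduce that the other two vertices run along two exponentially stretched curves.

Section~\ref{sec:stars} describes the surface near a typical edge between these curves. The star of the third vertex turns out to contain a long spiral. A simple closed polygon that spirals inward must come out again, and the returning arc provides one end of a diagonal. Counting these diagonals finishes the proof.

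\section{Diagonals of polyhedral surfaces}\label{sec:main}

We formulate our results in Section~\ref{sec:statement} and set up the limit object for the proof in Section~\ref{sec:limit}.

\subsection{The main theorem and its consequences}\label{sec:statement}

\begin{definition}
A \textit{polyhedral surface} is a closed connected surface embedded in $\R^3$ that consists of finitely many planar simple polygons, any two of which meet only in common vertices and edges. A \textit{diagonal} is a pair of vertices that is not joined by an edge.
\end{definition}

\begin{theorem}\label{th:main}
There are constants $c>0$ and $n_0$ such that every polyhedral surface with $n\geq n_0$ vertices has at least $cn^2$ diagonals. In particular, there are only finitely many combinatorial types of polyhedral surfaces without diagonals.
\end{theorem}

Triangulating the faces without new vertices does not create diagonals, and a triangulated surface stays embedded under small perturbations. So we assume from now on that all faces are triangles and that no four vertices are coplanar.

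\begin{corollary}\label{cor:genus}
If $\gen$ is large, every polyhedral surface of genus $\gen$ has at least $(1+c)\sqrt{12\gen}$ vertices, and no vertex-minimal triangulation of the orientable surface of genus $\gen$ is realizable in $\R^3$.
\end{corollary}

\begin{proof}
The number of edges is $3n-6+6\gen\leq(\frac12-c)n^2$. Hence $12\gen\leq(1-2c)n^2$, which gives the first claim. By Jungerman and Ringel \cite{JR80}, a minimal triangulation of genus $\gen\neq2$ has $\lceil(7+\sqrt{1+48\gen})/2\rceil=\sqrt{12\gen}+O(1)$ vertices.
\end{proof}

\subsection{The limit surface}\label{sec:limit}

For the rest of the paper, suppose that Theorem~\ref{th:main} is false. Then there are surfaces with $n_k\to\infty$ vertices and $o(n_k^2)$ diagonals. Let $P$ be their ultraproduct along a non-principal ultrafilter. It has an infinite number $n$ of vertices, with coordinates in the field $K$ of hyperreal numbers.

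We use homogeneous coordinates. A vertex is a vector in $K^4$ up to a positive factor, and edges and faces are the cones spanned by their vertices. An edge \textit{pierces} a face if it is not one of its sides and has an interior point in it. This never happens in $P$, in any linear coordinates.

We use the Loeb measures obtained by dividing cardinalities by $n$ for vertices and for the faces at a fixed vertex, by $n^2$ for pairs and for faces, and by $n^3$ for triples. Faces are taken with an ordering of their vertices. These measures are countably additive, they satisfy Fubini's theorem, and a set of positive measure contains an internal set of positive measure; see \cite{ES12}. The sets we measure arise from internal sets by countable Boolean operations and by conditions on the measures of sections. To \textit{shrink} a set means to replace it by a subset of positive measure. Any datum with countably many values can be made constant by shrinking. The \textit{rank} of an element in an internal linear order is the measure of the set of its predecessors.

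Almost every pair of vertices is an edge, and every edge lies in two faces. So a property of almost all pairs holds for all edges of almost every face. Likewise, a property of almost all faces holds for both faces at almost every pair.

\begin{lemma}\label{lem:acc}
Let $r$ be a measurable real function on a measurable set $\cS$ of faces, and distinguish one of the three vertices of each face by its position. Suppose that for almost every vertex $x$, the distribution of $r$ on the faces with distinguished vertex $x$ has no atoms. Then for almost every $F\in\cS$ and every real $\varepsilon>0$, each of the intervals $(r(F)-\varepsilon,r(F))$ and $(r(F),r(F)+\varepsilon)$ contains the values of a positive measure of faces with the same distinguished vertex.
\end{lemma}

\begin{proof}
For a finite atomless measure on $\R$, the exceptional values lie in countably many closed null intervals. Now apply Fubini's theorem.
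\end{proof}

The hypothesis holds whenever $r$ is a function of another vertex of the face and each of its values is taken by a null set of vertices.

\section{Stacks of faces}\label{sec:stack}

We construct a stack in Section~\ref{sec:existence} and study its edges in Section~\ref{sec:crossing}. The goal is Proposition~\ref{prop:spine} in Section~\ref{sec:spine}.

\subsection{Existence of a stack}\label{sec:existence}

\begin{proposition}\label{prop:stack}
In a suitable affine chart, there is an internal set of faces $abc$ of positive measure such that the vertical projections of $a$, $b$, $c$ lie within distance $10^{-4}$ of the respective corners of a fixed equilateral triangle of side length $1$.
\end{proposition}

\begin{proof}
By Forster's theorem \cite{F02}, if any four of $n>4$ vectors in $\R^4$ are independent, then an invertible linear map followed by normalization turns them into unit vectors with $\sum xx^T=\frac n4 I$. In this position, the mean of $\langle x,y\rangle^2$ over all pairs is $1/4$. We pass to standard parts.

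Suppose that the three vertices of almost every face become linearly dependent. Their Gram matrix $G$ has trace $3$ and rank at most $2$, so $\operatorname{tr}G^2\geq9/2$. Thus the three squared scalar products sum to at least $3/4$. By the value of the mean, equality holds for almost every face. Equality forces $G=\frac32(I-kk^T)$ for a unit vector $k$ with $k_i^2=1/3$. So $|\langle x,y\rangle|=1/2$ for almost all pairs. This is absurd, because some small spherical cap contains a positive measure of vertices.

Hence the distribution of the faces has a triple of independent vectors $e_1,e_2,e_3$ in its support. Complete it to a basis by $e_4$. Take the chart in which the first three coordinates sum to $1$, and let $e_4$ be vertical.
\end{proof}

We call this set of faces the \textit{stack} and denote its three clusters of vertices, in counterclockwise order, by $A$, $B$, $C$. All projected faces contain the center $o$ of the triangle. We order each cluster counterclockwise around $o$. After perturbing $o$ and the vertical direction, there are no ties.

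We order the faces by their altitude above $o$. If $F$ is lower than $F'$ there, then it is nowhere higher over the intersection of their projections, since otherwise their interiors would meet. In particular, if edges of $F$ and $F'$ cross in the projection, then the edge of $F$ passes strictly below the edge of $F'$.

\begin{definition}
The \textit{level} $\tau(F)\in\R$ of a face of the stack is its rank in this order.
\end{definition}

\subsection{Crossing edges and triangles of faces}\label{sec:crossing}

Let $\cS$ be a subset of the stack of positive measure. A cluster is \textit{exposed} in $\cS$ if none of its vertices used by $\cS$ lies over or under a face of $\cS$ that does not contain it.

\begin{lemma}\label{lem:cross}
The following statements and their cyclic permutations hold. In (ii) and (iii), all edges belong to faces of $\cS$.
\begin{enumerate}
\item If $\tau$ has no atoms on the faces of $\cS$ at almost every $a\in A$, then $A$ is exposed after shrinking $\cS$.
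\item If $A$ is exposed and $a<a'$, then edges $ab$ and $ca'$ cross in the projection, at an angular position between $a$ and $a'$.
\item If $A$ and $B$ are exposed, $a<a'$, and $b<b'$, then the levels of four faces containing $ca'$, $ab$, $a'b'$, $bc$ are not strictly monotone in this order.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{lem:acc}, we may shrink $\cS$ so that all levels lie in an interval $J$ and each remaining $a$ has faces of the stack with levels below and above $J$. If $a$ projects into a face $F\in\cS$, it lies both weakly below and weakly above $F$. So it is a vertex of $F$.

(ii) The projected triangle $oab$ is contained in the projection of a face, so it misses $a'$. Hence $ab$ meets the ray from $o$ to $a'$ before $a'$. Likewise, $ca'$ meets the ray to $a$ before $a$. So the edges cross between these rays.

(iii) By (ii), $ab$ crosses $ca'$ and $a'b'$ crosses $bc$. The same argument shows that $ab$ crosses $a'b'$. Suppose that the levels increase, and consider the plane through $a',b,c$. Since $ab$ passes above $ca'$, the vertex $a$ is above this plane. Since $a'b'$ passes below $bc$, the vertex $b'$ is below it. So $ab$ passes above $a'b'$, a contradiction. Decreasing levels are excluded in the same way.
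\end{proof}

A \textit{triangle of faces} in $\cS$ is a triple $(a,b,c)$ together with faces $F_{AB},F_{BC},F_{CA}\in\cS$ containing $ab$, $bc$, $ca$.

\begin{lemma}\label{lem:RS}
A positive measure of triples carry a triangle of faces in which $F_{AB}$ is lower than $F_{CA}$. The same holds for ``higher'' and for all cyclic permutations.
\end{lemma}

\begin{proof}
We may assume that $\cS$ is internal, of measure $\delta$. Put $\eta=\delta/100$. By the regularity lemma \cite{Sz78}, the graph of the edges $bc$ of $\cS$ has an $\eta$-regular equipartition into a finite number $k\geq1/\eta$ of parts. Mark the faces whose edge $bc$ does not lie in a regular pair of density at least $2\eta$. For each $a$ and each part, mark the lowest $4\eta n/k$ faces at $a$ whose second vertex is in the part, and the highest $4\eta n/k$ whose third vertex is in it.

Less than half of $\cS$ is marked, so a positive measure of vertices $a$ have an unmarked face $abc$. For such a face, at least $2\eta n/k$ vertices $b'$ in the part of $b$ lie in a lower face at $a$, and as many vertices $c'$ in the part of $c$ lie in a higher face at $a$. By regularity, at least $\eta(2\eta n/k)^2$ of the pairs $b'c'$ are edges of $\cS$.
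\end{proof}

\subsection{One vertex determines the level}\label{sec:spine}

\begin{proposition}\label{prop:spine}
After shrinking the stack and renaming the clusters cyclically, the level of a face depends only on its vertex in $C$.
\end{proposition}

\begin{proof}
If $\tau$ has an atom on the faces at each of a positive measure of vertices, we select one atom per vertex and are done. So suppose that there are no atoms at almost every vertex. By Lemma~\ref{lem:cross}~(i), all clusters are exposed in an internal set $\cS$ of positive measure.

Let $F=abc\in\cS$. A \textit{predecessor} of $F$ is a face of $\cS$ with an edge $a^-b$, where $a^-<a$. A \textit{successor} is one with an edge $ab^+$, where $b^+>b$. We say that $F$ has \textit{sign} $\epsilon=\pm1$ on the side $AB$ if there is an open interval $I\ni\tau(F)$ with rational endpoints such that
\[\epsilon\tau(F')\leq\epsilon\tau(F)\leq\epsilon\tau(F'')\]
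for all predecessors $F'$ and successors $F''$ with levels in $I$. Apply Lemma~\ref{lem:acc} to the faces with levels in each rational interval, using the ranks in $A$ and in $B$. It shows that almost every $F$ has predecessors and successors whose levels are arbitrarily close to $\tau(F)$ and different from it. Such a face has at most one sign on $AB$.

We make the same definitions for $BC$ and $CA$. Let $\cS'\subset\cS$ be a set of such faces, of positive measure, on which the signs and their intervals $I$, or the absence of a sign, are constant for each side. By Fubini's theorem, almost all triangles of faces in $\cS'$ have three distinct levels $\tau_{AB},\tau_{BC},\tau_{CA}$, and their triple $abc$ is not a face. We consider only these and put
\[s=\bigl(\operatorname{sgn}(\tau_{AB}-\tau_{CA}),\ \operatorname{sgn}(\tau_{BC}-\tau_{AB}),\ \operatorname{sgn}(\tau_{CA}-\tau_{BC})\bigr).\]

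Suppose that $\tau_{CA}<\tau_{AB}<\tau_{BC}$. By Lemma~\ref{lem:cross}~(iii) for the edges $ca$, $a^-b$, $ab^+$, $bc$, we have $\tau(F')\geq\tau(F'')$ for all predecessors and successors of $F_{AB}$ with levels in $(\tau_{CA},\tau_{BC})$. Letting either level tend to $\tau_{AB}$ shows that $AB$ has sign $-1$. In the reverse order it has sign $+1$. Thus a side that occurs with the middle level has a sign, and this sign determines $s$.

Suppose that $BC$ and $CA$ have the same sign $\epsilon$. Then $\epsilon\tau$ is nondecreasing in the third vertex among the faces of $\cS'$ at $a$, and also among those at $b$. If $F_{AB}=abc_0$, then both $\tau_{CA}-\tau_{AB}$ and $\tau_{BC}-\tau_{AB}$ have sign $\epsilon$ for $c>c_0$ and sign $-\epsilon$ for $c<c_0$. So $AB$ never has the middle level.

Among three signs two are equal. Hence at most two sides occur with the middle level, and at most two vectors $s$ occur. They are not opposite, since opposite vectors have the same middle side. So one entry of $s$ is constant, which contradicts Lemma~\ref{lem:RS}.
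\end{proof}

\section{A normal form for two clusters of vertices}\label{sec:normal}

From now on we write the faces of the stack as $uvz$, and $\tau(z)$ for their level. We choose coordinates in Section~\ref{sec:coordinates} and a notion of order of magnitude in Section~\ref{sec:magnitude}. Only the result, Proposition~\ref{prop:normal}, is used afterwards.

\subsection{Adapted coordinates}\label{sec:coordinates}

We discard the countably many levels that are taken by a positive measure of vertices $z$. Then $\tau$ has no atoms at the vertices $u$ and $v$, and we may assume that $A$ and $B$ are exposed. After each shrinking in Section~\ref{sec:coordinates}, we discard a null set so that each remaining level has a positive measure of faces arbitrarily close to it on both sides.

By Lemma~\ref{lem:acc}, almost every face $uvz$ has a positive measure of pairs $a_0>u$ and $b_0<v$ such that $a_0z$ and $b_0z$ are edges of our faces. By Fubini's theorem and shrinking, one pair $a_0,b_0$ serves for all faces. Let $\ell$ and $k$ be affine functions on the chart that vanish at $a_0$ and $b_0$, such that $\ell$ is constant on vertical lines and positive on $C$, and $k$ increases upward. Put $\theta=k/\ell$.

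Let $uvz$ and $u'v'z'$ be two faces. By Lemma~\ref{lem:cross}~(ii), the edge $uv$ crosses $a_0z'$ near $u$ and $b_0z'$ near $v$. Between these crossings it runs above the triangle $a_0b_0z'$ if $\tau(z')<\tau(z)$, and below it if $\tau(z')>\tau(z)$. So each point $q$ in the middle half of $uv$ satisfies $\ell(q)>0$ and
\begin{equation}\label{eq:theta}
\theta(z')<\theta(q)\ \text{ if }\tau(z')<\tau(z),\qquad \theta(z')>\theta(q)\ \text{ if }\tau(z')>\tau(z).
\end{equation}
In particular, $\theta(z)$ increases strictly with $\tau(z)$. Hence for each $u$ there is at most one level such that $\theta(u)$ lies weakly between the values $\theta(z')$ of all lower and all higher levels. For almost every face at $u$, this is not its own level. The same holds for $v$.

Choosing from a countable family with dense levels and shrinking, we obtain vertices $z^\pm$ such that all faces satisfy $\tau(z^-)<\tau(z)<\tau(z^+)$ and $\theta(u),\theta(v)\notin[\theta(z^-),\theta(z^+)]$. Define
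\[f=k-\theta(z^-)\ell,\qquad g=\theta(z^+)\ell-k,\qquad \zeta=f/g.\]
Then $fg<0$ at $u$ and at $v$, while $f,g>0$ at $z$ and at the points $(3u+v)/4$ and $(u+3v)/4$. Reversing the vertical direction exchanges $f$ and $g$. So after shrinking we may assume
\begin{equation}\label{eq:signs}
0<-3f(u)<f(v),\qquad 0<-3g(v)<g(u).
\end{equation}
By Lemma~\ref{lem:acc}, almost every face $uvz$ has a face $uv'z'$ for which $f(v')$ has smaller rank than $f(v)$ in $B$. Hence $3|f(u)|$ and $f(v)$ are separated by one of countably many values of $f$, one for each rational rank. The same holds for $g$. After shrinking, \eqref{eq:signs} therefore holds even if $u$ and $v$ belong to different faces.

For $F=uvz$ put $D(F)=f(v)/g(u)$. By \eqref{eq:signs}, $\zeta$ is at most $3D(F)/8$ at $(3u+v)/4$ and at least $8D(F)/3$ at $(u+3v)/4$. So \eqref{eq:theta} yields
\begin{equation}\label{eq:gap}
\zeta(z')<D(F)/2\ \text{ if }\tau(z')<\tau(z),\qquad \zeta(z')>2D(F)\ \text{ if }\tau(z')>\tau(z).
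\end{equation}
Using an intermediate level, we see that $\tau(F)<\tau(F')$ implies $4D(F)<D(F')$.

\subsection{Orders of magnitude}\label{sec:magnitude}

Let $N(F)$ be the set of $\lambda>0$ in $K$ such that only a null set of our faces has $D$ between $D(F)$ and $\lambda D(F)$. It is convex and contains $2$. Define $N(v)$ in the same way using the function $f$ on the vertices of $B$, and $N(u)$ using $1/g$ on $A$.

\begin{lemma}\label{lem:group}
There is a convex multiplicative subgroup $N\ni2$ of the positive elements of $K$ such that $N(u)=N(v)=N(F)=N$ for a positive measure of faces $F=uvz$.
\end{lemma}

\begin{proof}
On the faces at $u$, the function $D$ is proportional to $f(v)$. Let $F$ satisfy the conclusion of Lemma~\ref{lem:acc} at $u$, both for the level and for the rank of $f(v)$. If $\lambda\notin N(v)$, then a positive measure of faces at $u$ have $D$ between $D(F)$ and $\lambda D(F)$. One of them has a level different from $\tau(F)$. All faces of intermediate level have $D$ in the same range, so $\lambda\notin N(F)$. Conversely, if $\lambda\notin N(F)$, then this range contains all faces in an interval of levels adjacent to $\tau(F)$. These include a positive measure of faces at $u$, so $\lambda\notin N(v)$. By symmetry, $N(u)=N(F)=N(v)$ for almost every face.

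Considering the faces at a suitable fixed $u$, we get a set $V'$ of positive measure on which $N(v)$ is a constant set $N$, and whose vertices each lie in a positive measure of faces. Let $\lambda\in N$. An interval whose endpoints have ratio $\lambda$ contains $f(v)$ only for a null subset of $V'$. Otherwise some $v\in V'$ would have a positive measure of these values on both sides, contradicting $\lambda\in N(v)$. The same follows for the ratio $\lambda^j$, $j\in\mathbb Z$. Almost every $v\in V'$ has a positive measure of $V'$ in each interval of ranks adjacent to its own. For such a vertex, $\lambda^j\in N(v)=N$. As $N$ is convex, it is a group.
\end{proof}

\begin{definition}
A number $a\in K$ is a \textit{unit} if $|a|\in N$. We write $a\asymp b$ if $a/b$ is a unit, $a\ll b$ if $|a/b|$ is below $N$, and $a\lesssim b$ if one of these holds. We write $a\equiv b$ if $a-b\ll1$. The classes of the numbers $a\lesssim1$ under $\equiv$ are called \textit{residues}. They form an ordered field.
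\end{definition}

All nonzero reals are units. Since $N=N(v)$ is a countable intersection of internal intervals, these relations are measurable.

\subsection{Views and the normal form}\label{sec:views}

In linear coordinates $(h_0,h_1,f,g)$ on $K^4$, we call $\hat x=(h_0,h_1)$ the \textit{base part} of $x$ and write $|\hat x|$ for its maximum norm. With $h=h_0+h_1$, the \textit{height} of $x$ is $p=h_1/h$.

Suppose that a vertex $z$ has coordinates $(0,0,1,1)$. The \textit{view} of $x$ from $z$ is $\bar x=(\hat x,t)$, where $t=f-g$. If $h(x)>0$, we normalize $h(x)=1$ and draw $\bar x$ as the point $(p,t)$, with $p$ increasing upward and $t$ to the right. The \textit{depth} of $x$ is then $\min(f,g)$. Two points with the same view differ by a multiple of $z$. This gives our basic test: \textit{if $xyz$ is a face, no edge crosses $xy$ in the view with greater depth than $xy$ at the crossing.}

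\begin{proposition}\label{prop:normal}
There are linear coordinates $(h_0,h_1,f,g)$ and sets $U,V$ of vertices of positive measure, normalized by $h=1$, such that for all $u,u'\in U$ and $v,v'\in V$:
\begin{enumerate}
\item $|p(u)|<1/100$, $|p(v)-1|<1/100$, $|f(u)|<f(v)$, and $|g(v)|<g(u)$.
\item Only a null subset of $U$ has $g\asymp g(u)$. For each positive $\Lambda\gg1$, a positive measure of $U$ has $g$ in each of the intervals $(g(u)/\Lambda,g(u))$ and $(g(u),\Lambda g(u))$. The same holds for $f$ on $V$.
\item If $g(u)\ll g(u')$, then $p(u)-p(u')$ is a positive unit. If $f(v)\ll f(v')$, then $p(v')-p(v)$ is a positive unit.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose a vertex $z_0$ that lies in a positive measure of the faces $uvz_0$ of Lemma~\ref{lem:group}. Let $U$ and $V$ consist of their other vertices. Let $h_0,h_1$ be the first two barycentric coordinates of the vertical projection with respect to $a_0,b_0,z_0$. Then $\hat z_0=0$, and $h$ is within $10^{-3}$ of $1$ on $A\cup B$. Now (i) follows from Proposition~\ref{prop:stack} and \eqref{eq:signs}. Since $N(u)=N(v)=N$, statement (ii) holds after discarding a null set of faces at $z_0$. We may also assume that each vertex of $U\cup V$ is adjacent to almost every vertex.

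For a face $F=uvz_0$, \eqref{eq:gap} places $\zeta(z_0)$ between the values of $D$ on all lower and all higher levels. So $D(F)\asymp\zeta(z_0)$. To prove (iii), rescale $f$ and $g$ so that $\zeta(z_0)=1$ and $g(u)=1$. The edge $uv$ then has $t\lesssim1$ and depth $\lesssim1$ in the view from $z_0$.

Let $g(u')\gg1$. The partner of $u'$ in its face at $z_0$ has $f\asymp g(u')$. So by (ii), $u'$ has neighbors $v'\in V$ with $f(v')=\Lambda g(u')$, where $\Lambda\gg1$ is below any prescribed positive number $\gg1$. Where $t\lesssim1$, the edge $u'v'$ has depth $\asymp g(u')$ and height between $p(u')+1/(2\Lambda)$ and $p(u')+2/\Lambda$. It passes below $v$ and cannot cross $uv$. Hence $p(u)-p(u')\geq1/(2\Lambda)$ for all these $\Lambda$, so this difference is a positive unit. The claim for $V$ is symmetric.
\end{proof}

The normal form is symmetric under exchanging $(U,g,h_0)$ with $(V,f,h_1)$.

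\begin{example}
The following picture may guide the reader, but it is not used in the proof. In coordinates $(p,f,g)$, think of $u_i=(-\varepsilon i,0,M^i)$ and $v_j=(1+\varepsilon j,M^j,0)$ with $M$ huge. Let $z_k$ lie at infinity in the direction $(0,M^{k-1/2},1)$, and take the triangles $u_iv_jz_k$ with $j-i\in\{k-1,k\}$. Seen from $z_0$, the edges $u_iv_j$ of its triangles form the spiral $u_0,v_0,u_1,v_1,\ldots$.
\end{example}

\section{Vertex stars in the normal form}\label{sec:stars}

In Section~\ref{sec:nodes}, we define good faces, which resemble those of the example. Section~\ref{sec:closed} shows that their neighbors are good as well, and Section~\ref{sec:spirals} shows that they form spirals. We reach the contradiction in Section~\ref{sec:proof}.

\subsection{Nodes and good faces}\label{sec:nodes}

We fix a countable set of \textit{references} in $U\cup V$ that is dense with respect to the ranks of $g$ on $U$ and of $f$ on $V$. Choosing them one at a time outside null sets, we arrange that they are pairwise adjacent. We also arrange that for each reference $w$, almost every vertex $x$ is adjacent to $w$ and has $p(x)\not\equiv p(w)$. The latter is possible because only countably many residues of $p$ have positive measure, and each is null in $U\cup V$ by Proposition~\ref{prop:normal}. We single out references $w_0\in U$ and $w_1\in V$.

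Let $\gamma,\varphi>0$. A reference $w\in U$ is \textit{inner} if $g(w)\ll\gamma$ and \textit{outer} if $g(w)\gg\gamma$. The \textit{cut} of $\gamma$ is the set of heights above all outer and below all inner references in $U$. For $V$ we use $f$ and $\varphi$ in the same way. The cut of $\varphi$ lies above the inner and below the outer references in $V$.

\begin{definition}
The pair $(\gamma,\varphi)$, taken up to unit factors, is a \textit{node} if the following holds.
\begin{enumerate}
\item $w_0$ and $w_1$ are inner. For each positive $\Lambda\gg1$, a positive measure of $U$ has $g$ in each of $(\gamma/\Lambda,\gamma)$ and $(\gamma,\Lambda\gamma)$, and likewise for $V$, $f$, $\varphi$.
\item Only a null set of vertices $x$ satisfies $g(x)\asymp\gamma|\hat x|$, or $f(x)\asymp\varphi|\hat x|$, or $\gamma f(x)\asymp\varphi g(x)$, or has its height in one of the two cuts.
\end{enumerate}
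\end{definition}

Inequivalent values of $\gamma$ as in (i) have disjoint cuts, and the same holds for $\varphi$. So (ii) excludes only countably many classes of $\gamma$, $\varphi$, and $\varphi/\gamma$. By Proposition~\ref{prop:normal}, $(g(u),f(v))$ is therefore a node for a positive measure of pairs in $U\times V$. A height in a cut of a node differs by a unit from the height of each inner or outer reference.

When working at a node, we rescale $g$ and $f$ so that $\gamma=\varphi=1$.

\begin{definition}
At a node, a vertex has
\begin{itemize}
\item \textit{type $U$} if, with $h=1$, its height is in the cut of $\gamma$, $g$ is a positive unit, and $f\ll1$;
\item \textit{type $V$} if, with $h=1$, its height is in the cut of $\varphi$, $f$ is a positive unit, and $g\ll1$;
\item \textit{type $Z$} if, with $g=1$, $f$ is a positive unit and $h_0,h_1\ll1$.
\end{itemize}
All normalizations are by positive factors. A face $uvz$ is \textit{good} if its vertices have the types $U,V,Z$ at a common node. Put $D(uv)=f(v)/g(u)$. The face is \textit{positive} if $D(uv)\geq\zeta(z)$ and \textit{negative} if $D(uv)\leq\zeta(z)$, where we compare residues.
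\end{definition}

For almost every face, any two of its vertices $x,y$ satisfy the following at every node.
\begin{itemize}
\item[(T1)] $y$ is adjacent to all references, and $p(y)\not\equiv p(w_1)$.
\item[(T2)] If $x$ has type $U$, then $g(y)\not\asymp|\hat y|$ and $p(y)$ is not in the cut of $\gamma$. The symmetric statement holds for type $V$.
\item[(T3)] If $x$ has type $Z$, then $f(y)\not\asymp g(y)$. If in addition $f(y)\asymp|\hat y|$, then $p(y)$ is not in the cut of $\gamma$.
\end{itemize}
Indeed, for fixed $y$, each violation of (T2) or (T3) determines the class of $\gamma$, $\varphi$, or $\varphi/\gamma$. It therefore confines $x$ to a null set.

We next apply Lemma~\ref{lem:acc} to the good faces satisfying (T1), and separately to the positive and negative ones. As functions we take the measures of $\{u\in U:g(u)<\gamma\}$ and $\{v\in V:f(v)<\varphi\}$. For almost every good face $uvz$ this gives:
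\begin{itemize}
\item[(T4)] For each positive $\Lambda\gg1$, there are good faces satisfying (T1) that contain $v$, $u$, $z$, at nodes $(r,1)$, $(1,r)$, $(r,r)$, respectively, each with some $1/\Lambda<r\ll1$. The last one can be chosen positive if $uvz$ is positive, and negative if $uvz$ is negative.
\end{itemize}

A face is \textit{typical} if all faces that can be reached from it across finitely many edges satisfy (T1)--(T3), and (T4) if they are good. An edge is typical if its faces are. Almost every pair of vertices is a typical edge.

We use one convention throughout. Each argument below starts with finitely many numbers $\ll1$. They always include $f(w_1)$ and $g(w_0)$, which bound $|f|$ on $U$ and $|g|$ on $V$. We choose $\Lambda\gg1$ so that all of them are smaller than $\Lambda^{-100}$ in absolute value, and we call them \textit{negligible}. References and nodes are \textit{near} if their defining values lie between $1/\Lambda$ and $\Lambda$. Negligible numbers will only be multiplied by units and small powers of $\Lambda$, so we omit them from the formulas.

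\subsection{Neighbors of good faces are good}\label{sec:closed}

\begin{lemma}\label{lem:thin}
If $uvy$ is a typical face and $u,v$ have the types $U,V$ at a node, then $y$ has type $Z$ at this node.
\end{lemma}

\begin{proof}
Rescale so that $g(u)=f(v)=1$, and write base parts as $a\hat u+b\hat v$. In the coordinates $(a,b,f,g)$, we have $u=(1,0,0,1)$ and $v=(0,1,1,0)$. Normalize $y$ so that its largest coordinate has absolute value $1$. By (T2), either $f(y)$ and $g(y)$ are both negligible, or $a(y)$ and $b(y)$ are.

Project along $u$ and $v$ by $\pi=(f-b,g-a)$. Then $\pi(y)$ has coordinates $\lesssim1$, at least one of which is a unit. References in $U$ and $V$ are mapped to
\[(-\varepsilon,\ g-1+\varepsilon)\qquad\text{and}\qquad(f-1+\varepsilon,\ -\varepsilon),\]
respectively. Here $\varepsilon$ is a unit with $|\varepsilon|<1/40$, positive for inner and negative for outer references.

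Take near outer references $u',v'$ and near inner references $u'',v''$. In counterclockwise order, $\pi(v')$, $\pi(u')$, $\pi(v'')$, $\pi(u'')$ divide the plane into four convex sectors. The first two vectors lie in the open positive quadrant, and the last two in the open negative quadrant. The determinant of $\pi(y)$ with each of the four vectors is not $\ll1$. This is automatic for $u'$ and $v'$, and for $u''$ and $v''$ it holds once we avoid one residue of $\varepsilon$.

Hence $\pi(y)=\pi(Q)$, where $Q$ is a combination of the two references bounding its sector, with positive coefficients $\gtrsim\Lambda^{-2}$. One of these references is in $U$ and the other in $V$. So $f(Q)$ and $g(Q)$ are positive and $\gtrsim\Lambda^{-3}$. We have $Q=y+\alpha u+\beta v$ with
\[\alpha=g(Q)-g(y)=a(Q)-a(y),\qquad \beta=f(Q)-f(y)=b(Q)-b(y).\]
Suppose that $y$ does not have type $Z$. If $g(y)$ is negligible or negative, then $\alpha>0$ by the first formula. Otherwise $g(y)$ is a positive unit, $a(y)$ and $b(y)$ are negligible, and $f(y)$ is negligible or negative. Then $\pi(y)$ lies in the sector of $u'$ and $v''$. Both have a positive unit as coordinate $a$, so $\alpha>0$ by the second formula. By symmetry, $\beta>0$. Thus the edge containing $Q$ pierces $uvy$, a contradiction.
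\end{proof}

In particular, the typical good faces have positive measure.

For a good face $uvz$, we use the view from $z$ as follows. We multiply $f$ by a unit so that $f(z)=g(z)=1$, and we replace $h_i$ by $h_i-h_i(z)g$. Since $\hat z$ is negligible, this does not change the residues of the heights considered below.

\begin{lemma}\label{lem:window}
Let $uvz$ be a typical good face. In the view from $z$, let $xyz$ be a typical face such that $h(x)=h(y)=1$ and all coordinates of $x$ and $y$ are $\lesssim1$.
\begin{enumerate}
\item Let $w$ be an inner reference with $p(x),p(y)\not\equiv p(w)$, and suppose that $xy$ passes the height $p(w)$ at a unit value of $t$. Then at one end of $xy$, $f$ is a positive unit and $g\ll1$. At the other end, $g$ is a positive unit and $f\ll1$.
\item If $f(y)$ is a positive unit and $p(y)$ lies above all outer references in $U$ and below all those in $V$, then $y$ has type $V$.
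\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (T3), it suffices to show that each of $f$ and $g$ is a positive unit at some end. Otherwise the depth along $xy$ is bounded above by a negligible number. By symmetry, let $t>0$ at the crossing. By (T4), there is a vertex $z'$ of type $Z$ at a near node $(r,1)$ with $r\ll1$, and $z'$ is adjacent to $w$. Normalize $f(z')=1$, so that $\hat z'\ll1$ and $g(z')\asymp r$. For a positive unit $\lambda$, the point $w+\lambda z'$ has $p\equiv p(w)$, $t\equiv\lambda$, and positive depth $\gtrsim r$. So $wz'$ crosses $xy$ with greater depth, which is impossible.

(ii) By (T3), $g(y)\ll1$ and $p(y)$ is not in the cut of $\gamma$. Suppose that $p(y)$ lies strictly between the two cuts. By (T4), there is a good face $u_*v_*z$ at a node $(r,r)$, $r\ll1$, such that $p(y)-p(u_*)$ and $p(v_*)-p(y)$ are positive units. Along $u_*v_*$, both $t$ and the depth are $\ll1$. Let $u'\in U$ be a near outer reference. For $0\leq\lambda\lesssim1$, the point $y+\lambda u'/g(u')$ has $p\equiv p(y)$, $f\equiv f(y)$, and $g\equiv\lambda$. So $yu'$ crosses $u_*v_*$ with depth $\equiv f(y)$, which is impossible. Hence $p(y)$ is in the cut of $\varphi$.
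\end{proof}

\begin{proposition}\label{prop:closed}
The three neighbors of a typical good face are good at the same node.
\end{proposition}

\begin{proof}
Let $uvz$ be the face. By Lemma~\ref{lem:thin} and symmetry, it suffices to consider the neighbor $uyz$. We use the view from $z$.

Suppose first that $|\hat y|\ll\max(|f(y)|,|g(y)|)$, and normalize this maximum to $1$. By (T3), the three other coordinates of $y$ are negligible. For $0\leq\lambda\leq\Lambda^2$, the point $u+\lambda y$ therefore has $p\equiv p(u)$ and $t\equiv t(u)\pm\lambda$, and its depth is bounded above by a unit. For the sign $+$, choose near outer references $u',v'$ with $g(u')\ll f(v')$. The edge $u'v'$ passes the height $p(u)$ at a positive value $t\asymp f(v')$, with positive depth $\asymp g(u')\gg1$. So it crosses $uy$ with greater depth. For the sign $-$, the choice $f(v')\ll g(u')$ gives the same contradiction.

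So we may normalize $|\hat y|=1$, and then $f(y),g(y)\lesssim1$. By (T2), the residues of $\hat u$ and $\hat y$ are independent. Thus, as long as $uy$ stays at heights in $[-1,2]$, its values of $t$ and its depth are $\lesssim1$. Where $t\lesssim1$, an edge $u'v'$ between near outer references has positive depth $\gg1$. There its height is $\equiv p(u')$ if $g(u')\ll f(v')$, and $\equiv p(v')$ if $f(v')\ll g(u')$. So $uy$ cannot pass the height of any outer reference. It follows that $h(y)$ is a positive unit and that $p(y)$ lies between the outer references.

By (T2), $p(y)$ lies above the cut of $\gamma$. So $uy$ passes the heights of infinitely many inner references, with distinct residues. Since $t(u)$ is a unit, $t$ fails to be a unit for at most one of these residues. By Lemma~\ref{lem:window}~(i), $f(y)$ is a positive unit, and by (ii), $y$ has type $V$.
\end{proof}

\subsection{Spirals}\label{sec:spirals}

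We first show that the third vertex of a good face is determined by a residue and a sign.

\begin{lemma}\label{lem:apex}
Let $uvz$ and $u'v'z'$ be typical good faces at the same node, both positive or both negative. If $\zeta(z)\equiv\zeta(z')$, then $z=z'$.
\end{lemma}

\begin{proof}
By symmetry, let both faces be positive. Suppose that $z\neq z'$, and normalize $g(z)=g(z')=1$. Write the view of $z'$ from $z$ as $\delta e$, where $e=(\hat e,t(e))$ has norm $1$ and $\delta>0$ is negligible. Exchanging $z$ and $z'$ changes the signs of $\hat e$ and $t(e)$.

It suffices to find a good face $u_*v_*z$ at a near node and a reference $x$, either near or equal to $w_1$, such that
\begin{equation}\label{eq:cone}
e=\alpha\bar u_*+\beta\bar v_*-\lambda\bar x,\qquad 0<\alpha,\beta,\lambda\lesssim\Lambda.
\end{equation}
For then $z'+\delta\lambda x=\delta\alpha u_*+\delta\beta v_*+\mu z$ with $\mu\equiv1$, so the edge $z'x$ pierces this face.

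By (T4), choose a positive face $u_*v_*z$ at a near node $(r,r)$ with $r\ll1$, and choose such a face at $z'$ too. Let $q$ be the point of $u_*v_*$ at the height of $w_1$, and $q_0$ its point with $t=0$. Both are combinations of $u_*$ and $v_*$ with positive unit coefficients. Since the face is positive,
\[\bar q-\bar w_1=(0,\kappa)\ \text{ with }0<\kappa\asymp r,\qquad p(u_*)<p(q_0)<0.6.\]

If $t(e)$ is a unit, we may assume that it is positive. Then $e$ differs from $t(e)(\bar q-\bar w_1)/\kappa$ by a combination of $\bar u_*,\bar v_*,\bar w_1$ with coefficients $\lesssim1$. As $1/\kappa\gg1$, we get \eqref{eq:cone}.

Now let $t(e)$ be negligible. Choose references $w\in U$ and $w'\in V$ that are inner for the given node and outer for both auxiliary nodes. Write $\hat e=a\hat w+b\hat w'$. We may assume $a\geq0$.

Let $b<0$. The heights satisfy $p(w)<p(q_0)<p(w_1)<p(w')$, with unit differences. So $\hat w$ and $-\hat w'$ are combinations of $\hat q_0$ and $-\hat w_1$ with positive unit coefficients, and hence so is $\hat e$. The remaining error in $t$ is negligible. Correcting it by a multiple of $\bar q-\bar w_1$ gives \eqref{eq:cone}.

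Let $b\geq0$. Then $e=\alpha\bar u+\beta\bar v+(0,t')$ with positive units $\alpha,\beta$ and $t'\lesssim1$. Here $t'\neq0$ by general position. A near outer reference has a view $\bar x=\alpha'\bar u+\beta'\bar v+(0,T)$ with $\alpha',\beta'\lesssim1$ and $|T|\gg1$, where $T$ is negative for $x\in U$ and positive for $x\in V$. Choose $x$ so that $\lambda=-t'/T$ is positive. Since $\lambda\ll1$, we get \eqref{eq:cone} for the face $uvz$ itself.
\end{proof}

At a fixed node, let $\cZ$ be the set of residues of $\zeta(z)$ for all vertices $z$ of type $Z$ that are adjacent to all references. A \textit{gap} is the open interval between two consecutive elements of $\cZ$. For an edge $uv$ with ends of types $U,V$, let $\rho_i$ be the value of $f/g$ at its point of height $p(w_i)$. These numbers are units, and Proposition~\ref{prop:normal}~(i) gives $40\rho_0<D(uv)<\rho_1/40$. In the rest of this subsection, we compare residues.

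\begin{lemma}\label{lem:gaps}
Let $uv$ be a typical edge with ends of types $U,V$. The third vertices $z^-,z^+$ of its two faces can be named so that
\[\zeta(z^-)\leq\rho_0<D(uv)<\rho_1\leq\zeta(z^+),\]
and $(\zeta(z^-),\zeta(z^+))$ is a gap. Two such edges whose values of $D$ lie in the same gap have the same vertices $z^-,z^+$.
\end{lemma}

\begin{proof}
Let $uvz$ be one of the faces, and take the view from $z$. Let $z'$ represent an element of $\cZ$ with $1<\zeta(z')<\rho_1$. At the height of $w_1$, the edge $uv$ has a positive unit value of $t$ and depth $t/(\rho_1-1)$. The edge $w_1z'$ crosses it there with the greater depth $t/(\zeta(z')-1)$, which is impossible. Hence every element of $\cZ$ above $\zeta(z)$ is at least $\rho_1$. By symmetry, every element below $\zeta(z)$ is at most $\rho_0$.

By Lemma~\ref{lem:apex}, the two faces give distinct elements of $\cZ$. Applying the above to both faces proves the inequalities and shows that no element lies between them. The last statement follows from Lemma~\ref{lem:apex}.
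\end{proof}

\begin{proposition}\label{prop:spiral}
Let $u_0v_0z$ be a typical positive face. The link of $z$ continues as
\[\ldots,u_{-1},v_{-1},u_0,v_0,u_1,v_1,\ldots,\]
where each $u_iv_iz$ is positive and each $u_{i+1}v_iz$ is negative, for $i\in\mathbb Z$. In the view from $z$, put $f_i=f(v_i)$. Then $f_{i+1}>1600f_i$. The edge from $u_i$ to $v_i$ passes the height of $w_1$ upward with $f_i/2<t<2f_i$, and the edge from $v_i$ to $u_{i+1}$ passes it downward with $t\leq0$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:closed}, all these faces are typical and good at the same node. Suppose that two consecutive ones, say $uvz$ and $uv'z$, have the same sign. Then $D(uv)$ and $D(uv')$ lie in the same gap next to $\zeta(z)$. By Lemma~\ref{lem:gaps}, there is a vertex $z'\neq z$ with faces $uvz'$ and $uv'z'$. So the link of $u$ contains the cycle $v,z,v',z'$. This is impossible, since the link is a single cycle and $u$ has infinitely many neighbors. So the signs alternate.

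Lemma~\ref{lem:gaps} now gives $f_i>40g(u_i)$ and $g(u_{i+1})>40f_i$. This implies the growth of $f_i$ and the bounds for the upward crossings. For a downward crossing, it gives $\rho_1\leq\zeta(z)=1$, that is, $t\leq0$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:proof}

It remains to use that a vertex star is a simple closed spherical polygon.

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Lemmas~\ref{lem:thin} and~\ref{lem:gaps}, there is an internal set $\cS$ of typical positive faces that has positive measure. We assign to almost every face of $\cS$ a pair of vertices that is not a typical edge.

Let $F=u_0v_0z\in\cS$, with the notation of Proposition~\ref{prop:spiral}. In the view from $z$, let $L$ be the horizontal line through $w_1$, shifted by an amount $\ll1$ so that it misses all vertices. We choose $L$ internally, depending only on $z$. The link of $z$ is a simple closed polygon on the sphere of directions at $z$. So its consecutive crossings with $L$ have opposite directions. Both $u_0v_0$ and $u_1v_1$ cross upward. Hence the next crossing $q$ to the right of $u_0v_0$ is downward, and
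\[f_0/2<t(q)<2f_1.\]
Let $xy$ be the edge of the link through $q$. For each $z$, the assignment $F\mapsto xyz$ is injective. So $xyz$ is typical for almost every $F$, and after shrinking for every $F\in\cS$.

The path $u_2,v_2,u_3,v_3$ crosses $L$ upward to the right of $q$, then downward to its left, and then upward to its right again. So it turns around $q$ by more than $2\pi$ and meets every ray from $q$. Since $xy$ does not cross this path, $x$ and $y$ lie in its convex hull. Thus they have $h>0$, $t\lesssim1$, and heights between the outer references. By (T3), all their coordinates are $\lesssim1$.

By (T1), Lemma~\ref{lem:window} applies with $w=w_1$. It shows that one end, say $y$, has type $V$, and that the other has $t<0$. So $f(y)\equiv t(y)\geq t(q)$. Together with the convex hull bound, this gives
\[f_{-1}<f(y)<f_4.\]
The vertex $y$ is none of the $v_i$, because no edge of the spiral crosses $L$ downward at a positive unit value of $t$.

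Let $j\in\{-1,\ldots,3\}$ be the least index with $f_j\leq f(y)\leq f_{j+1}$, and put $u=u_{j+1}$. Then $D(uy)$ lies between $D(uv_j)$ and $D(uv_{j+1})$, whose residues belong to the two gaps next to $\zeta(z)$. Suppose that $uy$ is a typical edge. By Lemma~\ref{lem:gaps}, the residue of $D(uy)$ lies in one of these two gaps, and $uyz$ is a face. Then the edge $uz$ lies in the three faces $uv_jz$, $uv_{j+1}z$, and $uyz$, which is impossible. So $(u,y)$ is not a typical edge.

The internal map $F\mapsto(u,y)$ has fibers of bounded size. Indeed, $(u,y)$ determines the node and the residue of $D(uy)$. The residue of $\zeta(z)$ is equal to this residue or is its nearest element of $\cZ$ on one side. It determines $z$ by Lemma~\ref{lem:apex}. Finally, $u_0v_0$ is at most eight steps from $u$ in the link of $z$.

Hence a positive measure of pairs are not typical edges. But almost every pair is a typical edge. This contradiction shows that the limit surface $P$ does not exist.
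\end{proof}

\end{document}
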